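\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\TT}{\mathcal T}
\newcommand{\PP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Small steps for the relaxed Newton method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the degeneration of relaxed Newton maps as the step size tends to $0$. We prove that for every complex polynomial there is a set of real step sizes, of density one at $0$, for which almost every initial point converges to a root. We also prove a conjecture of Sutherland: a polynomial which is bad for Newton's method can be continued, through polynomials which are bad for smaller and smaller steps, to one with a degenerate Newton flow.
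\end{abstract}
\maketitle

\section{Introduction}

Let $P$ be a complex polynomial of degree $d\ge2$. For $0<h\le1$, the \emph{relaxed Newton map} of $P$ with step $h$ is
\[
N_{h,P}(z)=z-h\,\frac{P(z)}{P'(z)}.
\]
Its fixed points are the roots of $P$, which are attracting, and $\infty$, which is repelling. We say that $P$ is \emph{bad for $h$} if $N_{h,P}$ has an attracting cycle of period at least $2$. The method then fails on an open set of initial points. By McMullen's theorem \cite{Mc}, no fixed step gives a generally convergent algorithm for the polynomials of a degree $d\ge4$.

The map $N_{h,P}$ is the Euler approximation to the \emph{Newton flow} $\dot z=-P(z)/P'(z)$. Along this flow $\arg P$ is constant and $\log|P|$ decreases at unit speed, so all but finitely many trajectories end at roots \cite{Sm,STW}. The others end at \emph{saddles}, the zeros of $P'$ which are not roots. The flow is \emph{degenerate} if it has a multiple saddle or a \emph{saddle connection}, that is, a trajectory from one saddle to another.

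It is natural to ask whether, for a given polynomial, a small step restores the convergence enjoyed by the flow. For a non-degenerate flow every small step does, see \cite{FS,HP,Sa}. For an arbitrary polynomial, the spherical area of the set of non-converging points tends to $0$ with $h$ \cite{Me,HK2}, but this does not rule out attracting cycles. A saddle connection can be broken by giving $h$ a nonzero argument (complex steps are studied in \cite{FS}). For real $h$, however, it carries a critical point of $N_{h,P}$ towards a pole, however small $h$ is. Results for special classes of polynomials, and constructions of bad ones, can be found in \cite{PR,Pa}. To our knowledge, it was not known that every polynomial admits even one real step for which it is not bad. We show that most small steps are as good as one could ask.

\begin{theorem}\label{main}
For every polynomial $P$ of degree $d\ge2$ there is a set $\mathcal E\subset(0,1]$ with
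\[
\lim_{r\to0}\frac{\operatorname{Leb}(\mathcal E\cap(0,r))}{r}=0
\]
such that the following holds for all $h\in(0,1]\setminus\mathcal E$. The Fatou set of $N_{h,P}$ is the union of the basins of the roots, and the Julia set has Minkowski dimension less than $2$. In particular, the points converging to a root form an open dense set of full area.
\end{theorem}

No assumption is made on the roots or on the saddles. The exceptional set cannot be dispensed with, and the good maps need not be hyperbolic. Indeed, the polynomial $(z^2-1)^2+1$ is bad for some $h\in[\frac1{n+1},\frac1n]$ whenever $n$ is large, and for all small $h$ its relaxed Newton map has critical points which do not converge to a root (Remark \ref{example}).

Our second result lets the polynomial vary with the step. In connection with Smale's problem of describing the bad polynomials \cite{Sm}, Sutherland \cite[Conjecture 1]{Su} conjectured that any polynomial $P_1$ which is bad for $h=1$ belongs to a family $P_h$, $0<h\le1$, with $P_h$ bad for $h$, whose limit as $h\to0$ has a degenerate flow. Families of bad polynomials can be produced by quasiconformal surgery, see \cite{HK1,Kr}; the issue is the limit. We prove the conjecture and find all limits that can be reached with a cycle of constant period.

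\begin{theorem}\label{second}
Let $P$ have degree $d$ and suppose that $N_{1,P}$ has an attracting cycle of period $m\ge2$. For a polynomial $Q$ of degree $d$ with simple roots, the following are equivalent.
\begin{enumerate}
\item There is a continuous path $P_h$, $0\le h\le1$, of polynomials of degree $d$, having simple roots for $h<1$, such that $P_1=P$, $P_0=Q$, and $N_{h,P_h}$ has an attracting cycle of period $m$ for every $h>0$.
\item $Q'$ has a multiple zero.
\end{enumerate}
\end{theorem}

Thus one can always end at $z^d-1$. If $d\ge4$, one can also end at a flow with a saddle connection, by taking $Q'=z^{d-2}(z-1)$ and $Q(0)>0$ large. If $d=3$, a relaxed Newton map has at most one attracting cycle other than the roots. The period is then constant along any bad path, so a multiple saddle is the only degeneracy that can occur.

We outline the proof of Theorem \ref{main}. As $h\to0$, the maps $N_{h,P}$ converge to the identity away from the saddles. At a saddle of order $k$ they have the rescaling limit $w+w^{-k}$, in the sense of \cite{Ki}. A saddle connection joins an attracting petal of one such limit to a repelling petal of another, as in the parabolic implosion of Douady and Lavaurs \cite{Do}, with a phase which moves linearly with $1/h$. An analytic continuation argument shows that the phases along a chain of connections cannot cancel. Hence a critical orbit either escapes to a root, or meets the Julia set of a rescaling limit with nonzero speed. In the latter case we exclude parameters in the manner of Jakobson \cite{Ja}, using the bound periods of Benedicks and Carleson \cite{BC} and the distortion sums of Tsujii \cite{Ts}; for non-degenerate families of rational maps see \cite{Re,As}. The estimates must be uniform as the maps degenerate. What makes this possible is that an orbit can only return to a higher saddle by passing very near a pole, where it gains an arbitrarily large derivative.

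Section \ref{pre} contains the estimates for a single map with small step. We prove Theorem \ref{main} in Section \ref{pf}. Section \ref{cont}, which is independent of these two, proves Theorem \ref{second}.

\section{Preliminaries}\label{pre}

We describe the rescaling limits in Section \ref{resc} and the orbits away from the saddles in Section \ref{away}. Sections \ref{dist} and \ref{exp} give distortion and expansion estimates. For basic facts of complex dynamics we refer to \cite{Mi}.

Fix $P$ and put $v=P/P'$. If $P$ has only one distinct root, then $N_{h,P}$ is an affine contraction. So we assume that there is a saddle; there are at most $d-1$. We write
\[
h=\frac1{\nu+t},\qquad N=N_t=N_{h,P},
\]
where $\nu$ is a large real number and, unless stated otherwise, $t\in[0,1]$. All statements are for sufficiently large $\nu$. The constants implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ do not depend on $\nu$, on $t$, or on the orbit considered. The letter $\kappa$ denotes a sufficiently small constant of the same kind.

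\subsection{Rescaling limits}\label{resc}
Near a saddle $s$ of order $k$ we have $v(z)=-b(z-s)^{-k}(1+O(z-s))$ with $b\ne0$. Introduce the coordinate $w$ by
\[
z=s+(b/\nu)^{1/(k+1)}w,\qquad\text{and put }\ \ell_s=|b/\nu|^{1/(k+1)}.
\]
For bounded $w$, and uniformly for complex $|t|\le2$, the map $N$ takes the form $w+w^{-k}(1+o(1))$ as $\nu\to\infty$, and
\begin{equation}\label{height}
\nu\log\frac{P(s)}{P(z)}\longrightarrow\frac{w^{k+1}}{k+1}.
\end{equation}
Let $g=g_s$ be the map $w+w^{-k}$. Since
\begin{equation}\label{para}
g(w)^{k+1}=w^{k+1}+k+1+O(|w|^{-k-1}),
\end{equation}
the point $\infty$ is parabolic, with the $k+1$ attracting directions $w^{k+1}>0$. Call a critical point \emph{free} if it is not a pole. The free critical points of $g$ satisfy $w^{k+1}=k$, and they move outwards along these directions. Hence the Fatou set of $g$ is the union of the $k+1$ parabolic basins. The closure of the postcritical set is countable and meets the Julia set $J(g)$ only at $\infty$.

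Fix a large number $R$. Let $X_s$ be the disk $|w|\le R$ about $s$, let $X=\bigcup_sX_s$, and let $X'$ be the union of the disks $|w|\le R/2$.

\begin{lemma}\label{julia}
If $w\in J(g)$ is not an iterated preimage of $\infty$, then $|g^j(w)|\le R/2$ for infinitely many $j$, and $|(g^j)'(w)|\to\infty$ along these $j$.
\end{lemma}
\begin{proof}
By \eqref{para}, an orbit which stays in $R/2<|w|<\infty$ enters an attracting petal. This gives the first claim. Disks of a fixed radius about points of $J(g)\cap\{|w|\le R/2\}$ miss the postcritical set, so they pull back univalently. If the derivatives were bounded along a subsequence, Koebe's theorem would give a neighborhood of $w$ on which that subsequence of iterates is bounded. This is impossible at a Julia point.
\end{proof}

The function
\[
\chi(w)=\frac{w^{k+1}}{k+1}-\frac k2\log w
\]
satisfies $\chi\circ g=\chi+1+O(|w|^{-2k-2})$. So we may normalize the Fatou coordinates to be $\chi+o(1)$ in sectors about the attracting and repelling directions. An attracting coordinate extends to a map $\phi:\Omega\to\C$ on its basin, with $\phi\circ g=\phi+1$. The inverse of a repelling coordinate extends to a nonconstant meromorphic function $\psi$ on $\C$, with $\psi(\zeta+1)=g(\psi(\zeta))$.

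We recall that $\phi$ and $\psi$ are coverings over the complements of countable closed sets, compare \cite{BE}. For $\phi$, remove the integer translates of the images of the free critical points. An inverse branch over a small disk in the remaining set is obtained by translating the disk into the image of the petal and pulling back by an iterate of $g$. For $\psi$, remove the closure of the postcritical set. On a remaining disk about $\psi(\zeta)$, the branches of $g^{-n}$ sending $\psi(\zeta)$ to $\psi(\zeta-n)$ form a normal family. They therefore tend to $\infty$ through the repelling petal on the whole disk, and this defines the inverse branch.

\subsection{Orbits away from the saddles}\label{away}
Choose $\tau>0$ so that $\{|P|<2\tau\}$ lies in small round disks about the roots which are contracted by $N_{h,P}$ for all small $h>0$. Points of this set converge to a root without meeting $X$. Put $\TT=\{|P|<\tau\}$. With $k_s$ the order of $s$, set
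\[
\eps(z)=\frac1\nu\Big(1+\sum_s|z-s|^{-k_s-1}\Big),\qquad
\gamma(z)=\frac{\eps(z)^2}{1+|z|^2}.
\]
Outside $X'$, the function $\eps$ is as small as we wish once $R$ and $\nu$ are large. For $z\notin X'$, on the disk of radius $2|hv(z)|$ about $z$ we have $|hv'|\lesssim\eps(z)$ and $|h^2v(z)v''|\lesssim\gamma(z)$, with constants independent of $R$. In particular the free critical points of $N$, which solve $hv'=1$, lie in $X'$. They are simple, and they converge to those of the maps $g_s$. If $z\notin X'$ is not a root, Taylor's formula gives
\begin{equation}\label{taylor}
\frac{v(Nz)}{v(z)}=N'(z)+O(\gamma),\qquad
\log\frac{P(Nz)}{P(z)}=-h\Big(1+\frac h2v'(z)+O(\eps^2)\Big).
\end{equation}
These formulas also hold for complex $|t|\le2$.

We measure lengths near $z$ in the unit
\[
\ell(z)=\ell_s\ \text{ on }X_s,\qquad \ell(z)=\max(1,|v(z)|)/\nu\ \text{ outside }X.
\]
Note that $\ell(y)\asymp\ell(z)$ if $|y-z|\le\kappa\ell(z)$, and that $\ell\asymp|v|/\nu$ on $\{|P|\ge\tau/2\}\setminus X'$.

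\begin{lemma}\label{flow}
Let $z_j=N^j(z_0)$, and suppose that $z_j\notin X\cup\TT$ for $0\le j<n$. Then $|P(z_j)|$ is decreasing for $j\le n$, and
\[
n\lesssim\nu\log(2+|z_0|),\qquad \sum_{j<n}\gamma(z_j)\lesssim1,\qquad
|(N^n)'(z_0)|\,\ell(z_0)\asymp\ell(z_n).
\]
\end{lemma}
\begin{proof}
By \eqref{taylor}, the function $H=-\nu\log|P|$ increases by at least $1/2$ at each step. This bounds $n$. In a fixed neighborhood of $s$ and outside $X$ we have $\eps\lesssim(1+|H-H(s)|)^{-1}$, so these points contribute $O(1)$ to the sum. Elsewhere $\eps\lesssim1/\nu$, and the orbit has $O(\nu)$ points in the unit disk and in each annulus $2^q\le|z|\le2^{q+1}$, $q\geq0$. These points contribute $O(1/\nu)$. The last claim follows by multiplying the first formula of \eqref{taylor} along the orbit.
\end{proof}

\subsection{Distortion}\label{dist}
Define
\[
a(z)=|N'(z)|\frac{\ell(z)}{\ell(Nz)},\qquad
\delta(z)=\begin{cases}\min(a(z),1/a(z)),&z\in X,\\ 1,&z\notin X,\end{cases}
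\]
with $\delta=0$ at the saddles. Let $\omega=1/\delta$ on $X$ and $\omega=\gamma$ outside $X$.

\begin{lemma}\label{step}
Fix a small $w_1>0$.
\begin{enumerate}
\item Let $z\in X_s$ have coordinate $w$. If $|w|\ge w_1$, then $a(z)$ is comparable to the distance, in this coordinate, from $z$ to the free critical points of $N$. If $0<|w|<w_1$, then $|w|^{-1}\lesssim a(z)\lesssim|w|^{-d^2}$. In both cases $|Nz|\lesssim(1+a(z))^d$.
\item If $z\notin\TT$, $\delta(z)>0$ and $|y-z|\le\kappa\delta(z)\ell(z)$, then
\[
|N''(y)|\,\ell(z)\lesssim\omega(z)|N'(z)|,\qquad \delta(y)\asymp\delta(z),\qquad
|v(y)|/\nu\lesssim(1+a(z))\,\ell(Nz).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Outside $X$, use the estimates of Section \ref{away}. For $|w|\ge w_1$, use the convergence of $N$ to $g$ and the fact that $\ell(Nz)\asymp\ell_s$.

Let $|w|<w_1$ and put $r=|Nz-s|\asymp\ell_s|w|^{-k}$. Since $|N'(z)|\asymp|w|^{-k-1}$, we have $a(z)\asymp r/(|w|\,\ell(Nz))$. As $r\ge\ell_s$, the definition of $\ell$ gives $r^{-k}/\nu\lesssim\ell(Nz)\lesssim r$. Hence
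\[
1\lesssim |w|\,a(z)\lesssim(r/\ell_s)^{k+1}\asymp|w|^{-k(k+1)},
\]
and (1) follows because $k\le d-1$. In particular $\delta(z)\lesssim|w|$. So on the disk in (2) we have $|N''|\ell_s\lesssim|N'(z)|/|w|$, $|N'|\asymp|N'(z)|$ and $|v|/\nu\asymp r$. This gives the first and third estimates. It also gives $|Ny-Nz|\lesssim\kappa\ell(Nz)$, whence $a(y)\asymp a(z)$.
\end{proof}

From now on, an \emph{orbit} $z_0,z_1,\dots$ starts in $X$ and is stopped when it enters $\TT$ or hits a saddle. A time $j$ with $z_j\in X$ is a \emph{visit}. By Lemma \ref{flow}, an infinite orbit has infinitely many visits. Put
\[
D_n=\prod_{j<n}a(z_j),\qquad S_n=\sum_{\text{visits }j<n}\frac{D_j}{\delta(z_j)}.
\]
If $l$ is the last visit before $n\ge1$, then Lemma \ref{flow} gives
\begin{equation}\label{last}
D_n\asymp a(z_l)D_l\le S_n,\qquad\text{and hence}\qquad \sum_{j<n}\omega(z_j)D_j\lesssim S_n.
\end{equation}

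\begin{lemma}\label{shadow}
Let $z_0,\dots,z_n$ be an orbit of $N_t$, with $n\ge1$. Let $y_j=N_{t'}^j(y_0)$ and $e=|y_0-z_0|/\ell(z_0)>0$. Suppose that
\[
eS_n\le\kappa\qquad\text{and}\qquad\frac{|t-t'|}{\nu}\sum_{j\le n}\frac1{D_j}\le\kappa e.
\]
Then $|y_j-z_j|\asymp eD_j\ell(z_j)$ for $j\le n$. If $t=t'$, then also $\delta(y_j)\asymp\delta(z_j)$ for $j<n$, and the quantities associated with $y_0$ satisfy $D_j(y_0)\asymp D_j$ and $S_j(y_0)\lesssim S_j$ for $j\le n$.
\end{lemma}
\begin{proof}
Put $x_j=(y_j-z_j)/((N_t^j)'(z_0)\ell(z_0))$, so that $|y_j-z_j|=|x_j|D_j\ell(z_j)$. As long as $|x_j|\le2e$ and $j<n$, Lemma \ref{step}(2) applies by \eqref{last}. Since $|N_{t'}-N_t|\le|t-t'||v|/\nu^2$, it gives
\[
x_{j+1}=x_j\big(1+O(e\,\omega(z_j)D_j)\big)+O\Big(\frac{|t-t'|}{\nu}\Big(\frac1{D_j}+\frac1{D_{j+1}}\Big)\Big).
\]
By \eqref{last} and induction, $|x_j-x_0|\le e/2$ for all $j\le n$. If $t=t'$, the same lemma gives $\delta(y_j)\asymp\delta(z_j)$ and $N'(y_j)/N'(z_j)=1+O(e\,\omega(z_j)D_j)$. Thus $D_j(y_0)\asymp D_j$. Finally, if $y_j\in X$ but $z_j\notin X$, then $\gamma(z_j)\asymp1$. So $1/\delta(y_j)\lesssim\omega(z_j)$ whenever $y_j\in X$, and \eqref{last} bounds $S_j(y_0)$.
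\end{proof}

\subsection{Expansion}\label{exp}
We begin with two observations on how orbits move between the disks $X_s$.

(A) Suppose that two consecutive visits are to $X_s$ and $X_{s'}$, where $s'\ne s$ and $|P(s')|\ge|P(s)|$. We call the first of them an \emph{ascent}. \emph{At ascents, $a\to\infty$ uniformly as $\nu\to\infty$.} Indeed, if $w$ stays away from $0$, then the image point has bounded coordinate. To reach $X_{s'}$ it must cross a fixed annulus about $s$. This takes $\gtrsim\nu$ steps, so $|P|$ drops by a definite factor. Thus $w\to0$ at ascents, and Lemma \ref{step}(1) applies.

(B) \emph{An orbit starting in a fixed compact subset of the Fatou set of $g_s$ follows $g_s$ for a bounded time, after which its next visit, if any, is to a different disk.} Indeed, after a bounded time $\Re w^{k+1}>2R^{k+1}$. By \eqref{height}, $|P|$ is then less than its minimum on $X_s$, and it decreases until the next visit.

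Fix a small $\delta_*>0$. A visit is \emph{deep} if its coordinate is within $\delta_*$ of a free critical point of $g_s$. Since these points move outwards, (B) shows that an orbit changes disk between any two deep visits. From now on constants may depend on $\delta_*$.

\begin{lemma}\label{free}
If an orbit has no deep visit in $[m,n)$, then $D_m\lesssim D_n$ and $S_n-S_m\lesssim D_n$. If moreover it has an ascent in $[m,n)$, then $D_m/D_n\to0$ uniformly as $\nu\to\infty$.
\end{lemma}
\begin{proof}
From a visit which is not deep to the next visit, $D$ is multiplied by a factor $\asymp a\gtrsim1$. We claim that there is $p$ such that, among any $p$ consecutive visits to the same disk, none of them deep, there is one at which $D$ is at least twice its value at the first.

Otherwise there are counterexamples with $p,\nu\to\infty$, whose first points have coordinates tending to some $w$. By (B), $w\in J(g)$. If $w$ were an iterated preimage of $\infty$, then $a$ would tend to infinity at one of the first boundedly many visits, and $D$ would double. So Lemma \ref{julia} applies to $w$. Again $D$ doubles within a bounded time, and the claim follows.

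Hence there is $\lambda>1$ such that a block of $q$ such visits to one disk multiplies $D$ by $\gtrsim\lambda^q$. Fewer than $d$ blocks can follow one another without an ascent, since $|P(s)|$ decreases from block to block. By (A), each ascent makes up for the constants lost in these blocks. Therefore $D_n/D_j\gtrsim\lambda^q$ for $m\le j\le n$, where $q$ is the number of visits in $[j,n)$, with an additional factor tending to infinity if there is an ascent. Finally, $D_j/\delta(z_j)\lesssim D_{j+1}$ at each of these visits, so $S_n-S_m$ is bounded by a geometric series.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pf}

We shall show that the set of $t\in[0,1]$ for which the conclusion of the theorem fails has outer measure tending to $0$ as $\nu\to\infty$. It is enough to prove this along a subsequence of any given sequence $\nu\to\infty$. Sections \ref{pass} and \ref{begin} describe the beginning of the critical orbits along such a subsequence. Section \ref{close} controls their later returns, and Section \ref{end} estimates the excluded parameters.

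\subsection{Passage along separatrices}\label{pass}
By \eqref{height}, each basin $\Omega$ of $g_s$ corresponds to a trajectory of the Newton flow leaving $s$. We call it the \emph{separatrix} of $\Omega$. If it ends at a saddle $s'$, it arrives along a repelling direction of $g_{s'}$. In that case let $\psi$ be the function associated with this direction, and put $T=\log|P(s)/P(s')|>0$.

\begin{lemma}\label{transit}
After passing to a subsequence, the following hold for every basin $\Omega$.
\begin{enumerate}
\item If the separatrix ends at a root, then orbits starting in a compact subset of $\Omega$ follow $g_s$ for a bounded time, and then enter $\TT$ with no further visit.
\item If it ends at $s'$, there are $\theta\in\C$ and integers $m_\nu$ such that $N_t^{m_\nu}$, read in the coordinates at $s$ and $s'$, converges to
\[
L_\Omega(w,t)=\psi(\phi(w)-Tt+\theta).
\]
The convergence is locally uniform on the subset of $\Omega\times\{t\in\C:|t|<2\}$ where $L_\Omega$ is finite. Visits occur only within a bounded time of $0$ and of $m_\nu$.
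\end{enumerate}
\end{lemma}
\begin{proof}
In case (1) choose any $T$ with $|P(s)|e^{-T}<\tau/2$. The function $u=\log(P(s)/P)$ parametrizes the separatrix. For small $\eta$ it maps a domain $V$ along the separatrix conformally onto $\{|\Im u|<\min(\Re u,\,T-\Re u,\,\eta)\}$. On $V$ we have $\eps\lesssim|\nu u|^{-1}+|\nu(T-u)|^{-1}$, and $\log v$ has a branch with bounded imaginary part. By \eqref{taylor}, the function
\[
\Phi=(\nu+t)u+\tfrac12\log v
\]
satisfies $\Phi\circ N=\Phi+1+O(\eps^2)$.

Fix a large integer $p$, and let $z_j$ be the orbit of a point $w$ in a compact subset of $\Omega$. Since $\chi(g^p(w))-\phi(w)-p\to0$ as $p\to\infty$, the number $\nu u(z_p)$ has real part $\sim p$ and imaginary part bounded independently of $p$. As long as the orbit stays in $V$ with $\Re(\nu u)\le\nu T-p$, this real part increases by about $1$ at each step. So $\sum\eps^2=O(1/p)$, and
\begin{equation}\label{Phi}
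\Phi(z_j)=\Phi(z_p)+j-p+O(1/p).
\end{equation}
This in turn keeps $\Im(\nu u)$ bounded. Hence the orbit does stay in $V\setminus X$ up to the first time $j$ at which $\Re(\nu u)>\nu T-p$. This proves (1).

In case (2), on bounded sets in the two coordinates we have $\Phi=\chi_s+\beta_\nu+o(1)$ near $s$, and $\Phi=(\nu+t)T+\chi_{s'}+\beta'_\nu+o(1)$ near $s'$. The constants $\beta_\nu,\beta'_\nu$ have bounded imaginary parts. Choose $m_\nu$ and the subsequence so that $m_\nu-\nu T+\beta_\nu-\beta_\nu'\to\theta$. By \eqref{Phi}, the repelling Fatou coordinate of $z_j$ is
\[
\phi(w)-Tt+\theta-(m_\nu-j),
\]
up to an error which tends to $0$ as first $\nu\to\infty$ and then $p\to\infty$. For fixed $p$, the integer $m_\nu-j$ is therefore positive and bounded. During the remaining $m_\nu-j$ steps $N$ is approximated by $g_{s'}$, because the limit orbit avoids the pole when $L_\Omega$ is finite. The functional equation of $\psi$ gives (2).
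\end{proof}

Let $\xi_0$ be a free critical point of some $g_s$, regarded as a constant function of $t$. A \emph{chain} on a disk in the $t$-plane is a sequence of holomorphic functions
\[
\xi_j(t)=L_{\Omega_j}(\xi_{j-1}(t),t),\qquad 1\le j\le q,
\]
where $\xi_{j-1}$ takes values in the basin $\Omega_j$. Since $|P|$ decreases along connections, $q<d$.

\begin{lemma}\label{nonconst}
None of $\xi_1,\dots,\xi_q$ is constant.
\end{lemma}
\begin{proof}
The function $\xi_1$ extends to a nonconstant meromorphic function on $\C$. Suppose that $\xi_j$ is constant, with $j\ge2$. We use the classical \emph{Iversen property} of a germ at $t_0$: every path in $\C$ starting at $t_0$ is uniformly approximated by paths starting at $t_0$ along which the germ continues analytically.

This property is preserved by adding a linear function. Moreover, let $F$ be one of the maps $\phi,\psi$, and suppose that $F\circ f$ has the property. Then so does $f$, with continuations taking values in the domain of $F$. This is clear if $F\circ f$ is constant. Otherwise, perturb a path of continuation so that, after its initial point, $F\circ f$ avoids the countable set over which $F$ fails to be a covering; then lift.

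We apply these two remarks to $\xi_i=\psi_i(\phi_i\circ\xi_{i-1}-T_it+\theta_i)$ for $i=j,j-1,\dots,2$. It follows that $\xi_1$ has the Iversen property with values in $\Omega_2$. Thus $\xi_1^{-1}(\Omega_2)$ is dense in $\C$. But $\xi_1$ has dense image, so it maps a nonempty open set into one of the other basins of the same rescaling limit. This is a contradiction.
\end{proof}

\subsection{The beginning of the critical orbits}\label{begin}
By a \emph{critical orbit} we mean the orbit $z_j(t)$ of $z_0=N_t(c)$, where $c=c(t)$ is a free critical point.

\begin{proposition}\label{start}
Up to a null set, $[0,1]$ is a countable union of compact sets $E$ with the following property. For each critical orbit, one of the following holds uniformly for $t\in E$ and large $\nu$.
\begin{enumerate}
\item The orbit enters $\TT$ after boundedly many visits, each with $\delta\gtrsim1$.
\item There are a saddle $s$ and a time $m=m(\nu)$, preceded by boundedly many visits, each with $\delta\gtrsim1$, such that the coordinate of $z_m(t)$ at $s$ converges to a continuous function $\xi(t)$. The set $\xi(E)$ lies in $J(g_s)\cap\{|w|<R\}$ and contains no iterated preimage of $\infty$. Moreover,
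\begin{equation}\label{speed}
|z_m(t)-z_m(t')|\asymp\ell_s|t-t'|\qquad(t,t'\in E).
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
Given $t_0$, build a chain near $t_0$ for as long as $\xi_j(t_0)$ lies in a basin whose separatrix is a connection. By Lemma \ref{nonconst}, after discarding countably many $t_0$ at each stage, we may assume for $j\ge1$ that $\xi_j'(t_0)\ne0$, and that $\xi_j(t_0)$ is not in the grand orbit of $\infty$ or of a critical point. By Lemma \ref{transit}, the critical orbit follows this chain uniformly on a complex neighborhood of $t_0$. The limits of its visits are neither poles nor critical points.

If the chain ends in a basin whose separatrix leads to a root, we are in case (1). Otherwise it ends in $J(g_s)$. By Lemma \ref{julia} we can then compose its last function with an iterate of $g_s$, to obtain $\xi$ with $|\xi(t_0)|<R$ and $\xi'(t_0)\ne0$. Since the convergence is holomorphic, \eqref{speed} holds near $t_0$.

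Sort the points $t_0$ into countably many Borel sets according to their chains, outcomes and neighborhoods, the latter taken from a countable basis. Exhausting these sets by compact subsets gives the sets $E$.
\end{proof}

We now fix such a set $E$, on which constants may depend. Choose $\delta_*$ so small that none of the initial visits in the proposition is deep, and that the free critical points of each $g_s$ are at distance more than $2\delta_*$ from $J(g_s)$. Then, for every fixed $K$, for large $\nu$ and all $t\in E$:
\begin{equation}\label{early}
\parbox{0.85\textwidth}{a visit $n$ of a critical orbit with $S_n\le K$ is not deep, and satisfies $\delta(z_n)\gtrsim_K1$ and $D_n\gtrsim1+S_n$; in case (2), also $n-m\lesssim_K1$.}
\end{equation}
The constant in $D_n\gtrsim1+S_n$ does not depend on $K$. In case (1), this is Lemma \ref{free}. In case (2), use Lemma \ref{julia} and compactness: the points of $\xi(E)$ make any prescribed number of returns to $|w|<R$ within a bounded time, while staying in $J(g_s)$ and away from $0$. For large $\nu$ the critical orbit follows them. These visits are not deep, so by Lemma \ref{free} they satisfy $D_n\gtrsim1+S_n$, and each adds $\gtrsim1$ to $S$.

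\subsection{Close returns}\label{close}
Put $\alpha=1/(28d^2)$. The next lemma says that any orbit recovers from its deep visits, provided the critical orbits behave well up to a suitable scale.

\begin{lemma}\label{bind}
Let $c_1>0$. The following holds for $\nu$ large depending on $c_1$, for all $0<\eta\le1$, with constants depending on $c_1$ but not on $\eta$. Suppose that every visit $j$ of a critical orbit with $S_j\le\eta^{-2}$ satisfies
\begin{equation}\label{hyp}
\delta(z_j)\ge c_1(1+S_j)^{-\alpha},\qquad D_j\ge c_1(1+S_j)^{1-3\alpha}.
\end{equation}
Let $n$ be a visit of an arbitrary orbit, with $\delta(z_j)\ge\eta$ for $j<n$. Then $S_n/D_n\lesssim\eta^{-2-6\alpha}$. Moreover,
\[
\text{either}\quad S_n/D_n\lesssim\eta^{-6\alpha}\quad\text{or}\quad\delta(z_n)\gtrsim\eta^{2\alpha}.
\]
\end{lemma}
\begin{proof}
Write $U_j=S_j/D_j$. Let $m<n$ be a deep visit and put $r=\delta(z_m)=a(z_m)\ge\eta$. Let $z'_j$ be the critical orbit of the nearby critical point, with quantities $D'_j,S'_j$. Then $|z_{m+1}-z_0'|\asymp r^2\ell(z'_0)$. Let $p$ be the last time of this critical orbit with $r^2S'_p\le\kappa$. It exists, since by \eqref{hyp} each visit in this range adds at least $c_1$ to $S'$. Put $m'=m+1+p$, and call the times strictly between $m$ and $m'$ \emph{bound}. By Lemma \ref{shadow}, for $0\le j\le p$,
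\begin{equation}\label{bound}
D_{m+1+j}\asymp rD_mD'_j,\qquad S_{m+1+j}-S_m\lesssim D_m/r+rD_mS'_j\lesssim D_m/r.
\end{equation}
By \eqref{last} and \eqref{hyp}, $D'_j\gtrsim1$. So a bound time $i=m+1+j$ satisfies
\begin{equation}\label{during}
U_i\lesssim U_m/r+r^{-2},\qquad \delta(z_i)\asymp\delta(z'_j)\gtrsim r^{2\alpha}.
\end{equation}

Suppose that $m'\le n$. Then $z'_p\notin\TT$, for otherwise $|P(z_{m'})|<2\tau$ and $n$ could not be a visit. Hence $p$ is a visit of the critical orbit, and by \eqref{hyp},
\[
\kappa r^{-2}<S'_p+D'_p/\delta(z_p')\lesssim D'_p(1+S'_p)^{3\alpha}\lesssim D'_p\,r^{-6\alpha}.
\]
Together with \eqref{bound}, this gives
\begin{equation}\label{after}
U_{m'}\lesssim r^{1-6\alpha}U_m+r^{-6\alpha}.
\end{equation}

Let $m_1$ be the first deep visit, and let $m_{l+1}$ be the first deep visit which is at least $m'_l$, considering only times less than $n$. Write $r_l=\delta(z_{m_l})$. Lemma \ref{free} and \eqref{after} give $U_{m_1}\lesssim1$ and
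\[
U_{m_{l+1}}\le\vartheta_lU_{m_l}+O(\eta^{-6\alpha}),\qquad
\vartheta_l\asymp r_l^{1-6\alpha}\,\frac{D_{m'_l}}{D_{m_{l+1}}}\lesssim1.
\]
If there is an ascent in $[m_l,m_{l+1})$, then $\vartheta_l\to0$ uniformly as $\nu\to\infty$. Indeed, the ascent is not at $m_l$, by (A). If it is at a bound time, then (A) and \eqref{during} force $r_l\to0$. Otherwise Lemma \ref{free} applies.

The orbit changes disk between $m_l$ and $m_{l+1}$. So among any $d$ consecutive such intervals, one contains an ascent. For large $\nu$, the product of any $d$ consecutive $\vartheta_l$ is therefore at most $1/2$. It follows that $U_{m_l}\lesssim\eta^{-6\alpha}$ for all $l$. If $n$ is a bound time for the last $m_l$, we conclude by \eqref{during}. Otherwise \eqref{after} and Lemma \ref{free} give $U_n\lesssim\eta^{-6\alpha}$.
\end{proof}

We choose a large $M$, then $K$ large in terms of $M$, and finally $\nu$ large. A visit $n$ of a critical orbit is a \emph{violation} if
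\[
S_n\ge M\qquad\text{and}\qquad\delta(z_n)<S_n^{-\alpha}.
\]
For $t\in E$, let $S^*(t)$ be the least value of $S_n$ over the violations of all critical orbits, with $S^*(t)=\infty$ if there is none. By \eqref{early}, hitting a saddle or a critical point is a violation.

\begin{proposition}\label{growth}
Let $t\in E$, and let $n$ be a visit of a critical orbit with $M\le S_n\le S^*(t)$. Then $D_n\ge S_n^{1-3\alpha}$. If $n$ is a violation, then $D_n\ge S_n^{1-7\alpha^2}$.
\end{proposition}
\begin{proof}
For $S_n\le K$ this follows from \eqref{early}, as $M$ is large. For $S_n>K$ we use induction, assuming the statement for all visits of all critical orbits with $S\le S_n/2$. Put $\eta=S_n^{-\alpha}$. Since $\eta^{-2}\le S_n/2<S^*(t)$, the induction hypothesis and \eqref{early} give \eqref{hyp}, with $c_1$ depending on $M$ but not on $K$. The visits $j<n$ are not violations. So they satisfy $\delta(z_j)\ge\eta$, where for $S_j<M$ we use \eqref{early} and the fact that $K$ is large.

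Lemma \ref{bind} now gives $S_n/D_n\lesssim_M S_n^{2\alpha+6\alpha^2}$. At a violation we have $\delta(z_n)<\eta$. For large $K$ this excludes the second alternative of that lemma, so $S_n/D_n\lesssim_M S_n^{6\alpha^2}$. As $S_n>K$, the constants are absorbed by increasing the exponents to $3\alpha$ and $7\alpha^2$.
\end{proof}

Each visit adds at least $D_n$ to $S$. Therefore, for $A\ge M$,
\begin{equation}\label{count}
\#\{\text{visits }n:\ A\le S_n<2A,\ S_n\le S^*(t)\}\lesssim A^{3\alpha}.
\end{equation}

\subsection{Proof of Theorem \ref{main}}\label{end}
We first estimate the set of parameters with a violation.

\begin{proposition}\label{measure}
For large $\nu$, the set $\{t\in E:S^*(t)<\infty\}$ has outer measure $\lesssim M^{-14\alpha^2}$, with a constant independent of $M$.
\end{proposition}
\begin{proof}
Fix a critical orbit and $A=2^qM$, $q\ge0$. Let $E_A$ be the set of $t\in E$ for which this orbit has a violation $n=n(t)$ with $S_n=S^*(t)\in[A,2A)$. It suffices to show that $E_A$ has outer measure $\lesssim A^{-14\alpha^2}$. As $M$ is large, we may assume that we are in case (2) of Proposition \ref{start}. Then $n>m$ and $D_m\asymp1$.

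We claim that, for $t\in E_A$, the sum $\nu^{-1}\sum_{j=m}^{n}D_j^{-1}$ is as small as we wish. Let $l<l'\le n$ be consecutive visits. For $l<j\le l'$ we have $D_j\asymp D_{l'}$. Also $a(z_l)\lesssim D_{l'}$, since $D_l\gtrsim1$. By Lemmas \ref{flow} and \ref{step}(1), $l'-l\lesssim\nu\log(2+D_{l'})$. So these times contribute $\lesssim D_{l'}^{-1/2}$. By Proposition \ref{growth} and \eqref{count}, the total over all $l'$ with $S_{l'}>K$ is $\lesssim K^{3\alpha-(1-3\alpha)/2}$. By \eqref{early}, the remaining times contribute $\lesssim_K1/\nu$. This proves the claim.

Let $I$ be an interval of length $\kappa/A$, and let $t,t'\in I\cap E_A$ be distinct. By \eqref{speed} and the claim, Lemma \ref{shadow} applies to the orbit starting at $z_m(t)$. Thus
\begin{equation}\label{param}
|z_j(t')-z_j(t)|\asymp|t-t'|\,D_j(t)\,\ell(z_j(t))\lesssim\kappa\,\ell(z_j(t)),\qquad m\le j\le n(t).
\end{equation}
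Exchanging $t$ and $t'$, we get $D_j(t)\asymp D_j(t')$ for $m\le j\le\min(n(t),n(t'))$. By Lemma \ref{step}(1), at a violation the orbit lies within $O(A^{-\alpha/d^2})=O(A^{-28\alpha^2})$ of a saddle or a free critical point, in the coordinate $w$.

Suppose that $n(t')<n(t)$. Then by \eqref{param} the time $n(t')$ is also a visit for $t$, and it contributes $\gtrsim A^{1-7\alpha^2}$ to $S_{n(t)}(t)<2A$. So the function $n$ takes $\lesssim A^{7\alpha^2}$ values on $I\cap E_A$.

Suppose that $n(t')=n(t)$. Then by \eqref{param} the two violations are near the same saddle or critical point, and this point moves by $O(|t-t'|)=O(1/A)$. Hence $|t-t'|\,A^{1-7\alpha^2}\lesssim A^{-28\alpha^2}$.

Altogether $I\cap E_A$ has outer measure $\lesssim A^{-1-14\alpha^2}$, and $O(A)$ intervals $I$ cover $[0,1]$.
\end{proof}

For the remaining parameters we use the following result of Graczyk and Smirnov, which we state in the case that no critical orbit meets another critical point. Derivatives are taken in the spherical metric.

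\begin{theorem}[{\cite[Section 1.2]{GS}}]\label{GS}
Let $F$ be a rational map without parabolic cycles, and let $\mu$ bound the local degrees of its critical points in the Julia set. Suppose that, for some $0<\beta<2/(\mu+2)$, each of these points $c$ satisfies $\sum_n|(F^n)'(F(c))|^{-\beta}<\infty$. Then the Julia set is the whole sphere or has Minkowski dimension less than $2$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $t\in E$ with $S^*(t)=\infty$. In the next two paragraphs constants may depend on $h$; in particular $\ell(z)\asymp1+|z|$.

A critical orbit which does not converge to a root is infinite, avoids the critical points, and has $S_n\to\infty$. Let $l<l'$ be consecutive visits with $S_l\ge M$, and let $l<j\le l'$. Since $S_l^{-\alpha}\le a(z_l)\le S_l^\alpha$, Proposition \ref{growth} and Lemmas \ref{flow} and \ref{step}(1) give
\[
D_j\gtrsim S_l^{1-4\alpha},\qquad|z_j|\lesssim S_l^{d\alpha},\qquad l'-l\lesssim\log S_l.
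\]
So the spherical derivative of $N^j$ at $z_0$ is $\asymp D_j/(1+|z_j|)\gtrsim S_l^{1/2}$. Hence $z_0$ is in the Julia set. By \eqref{count}, the series in Theorem \ref{GS} converges for $\beta=1/(d+2)$, because $3\alpha<\beta/2$. The critical points which are not free map to the repelling fixed point $\infty$, and their series converge as well. All local degrees are at most $d$.

Thus every critical point lies in the Julia set or in the basin of a root. So $N$ has no parabolic cycle, and no attracting cycle other than the roots. Suppose that it had a rotation domain. An orbit on an invariant curve there never enters $\TT$, so it has infinitely many visits. It satisfies $\inf\delta(z_j)>0$ and $D_n\asymp1$, whence $S_n/D_n\to\infty$. This contradicts Lemma \ref{bind}, as \eqref{hyp} holds at all visits of the critical orbits. By Sullivan's theorem and the classification of periodic components, the Fatou set is the union of the basins of the roots. Theorem \ref{GS} bounds the dimension of the Julia set.

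Since $M$ is arbitrary, Proposition \ref{measure} shows that the set of $t\in E$ for which the conclusion fails has outer measure tending to $0$. Finitely many sets $E$ cover $[0,1]$ up to arbitrarily small measure, so the same holds on $[0,1]$. We have proved this along a subsequence of any sequence, and hence as $\nu\to\infty$. Therefore the exceptional steps in $[\frac1{n+1},\frac1n]$ have outer measure $o(n^{-2})$. Summing over $n$ completes the proof.
\end{proof}

\begin{remark}\label{example}
Let $P=(z^2-1)^2+1$. The real axis is invariant and contains no root, and for small $h$ the two free critical points near the saddle $0$ are real. So they do not converge to a root. Let $c$ be the positive one. The segment $(0,1)$ is a saddle connection, and at $s=1$ the real axis corresponds to $i\mathbb R\subset J(g_s)$, in which the iterated preimages of $0$ are dense. By Lemma \ref{transit}, some iterate of $c$ therefore crosses the pole $1$ as $t$ runs through a subinterval of $[0,1]$. As it approaches the pole from the right, the next iterate moves continuously from a small neighborhood of $1$ to $-\infty$, and so it meets $c$. Hence, for every large $\nu$, some $t\in[0,1]$ gives a superattracting cycle which is not a root.
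\end{remark}

\section{The continuation of bad polynomials}\label{cont}

Section \ref{key} shows that attracting cycles of bounded period can persist as $h\to0$ only near a multiple critical point. In Section \ref{pf2} we deduce the converse from this fact and the irreducibility of the locus of such polynomials.

\subsection{A key lemma}\label{key}
Here $h$ may be complex, and the limit polynomial may have multiple roots.

\begin{lemma}\label{limit}
Let $P_n\to Q$ be monic polynomials of degree $d$, where $P_n$ has simple roots, and let $h_n\to0$ in $\C\setminus\{0\}$. Suppose that each $N_n=N_{h_n,P_n}$ has a cycle of period $m\ge2$ with multiplier of modulus less than $1$. Then $Q'$ has a multiple zero.
\end{lemma}
\begin{proof}
Suppose that the zeros $s$ of $Q'$ are simple, and let $s_n\to s$ be the zeros of $P_n'$. Then
\[
v_n=\frac{P_n}{P_n'}=\frac zd+e_n+\sum_s\frac{b_{n,s}}{z-s_n},\qquad b_{n,s}=\frac{P_n(s_n)}{P_n''(s_n)}\ne0,
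\]
with bounded coefficients. Near $s_n$ we have $v_n=b_{n,s}/(z-s_n)+O(|b_{n,s}|+|z-s_n|)$. So in the coordinate $w=(z-s_n)/\sqrt{-h_nb_{n,s}}$, the maps $N_n$ converge to $g(w)=w+1/w$ on $\C\setminus\{0\}$, and $N_n'=1-w^{-2}+O(h_n)$.

Pass to a subsequence so that each point $z_n$ of the cycle is of one of two kinds: either one of its coordinates has a finite limit $w$, or all of them tend to $\infty$. For the second kind, $N_n'(z_n)\to1$. For the first kind, $\Re w=0$. Indeed, otherwise $w$ would be periodic under $g$, whereas $|\Re g(w)|>|\Re w|$ off the imaginary axis. So $|N_n'(z_n)|\to1+|w|^{-2}\in(1,\infty]$. As the cycle is attracting, all its points are of the second kind.

Then $h_nv_n'\to0$ uniformly on the segments joining consecutive points of the cycle. Hence $v_n(N_n^jz_n)=v_n(z_n)(1+o(1))$ for $0\le j<m$, and
\[
0=N_n^m(z_n)-z_n=-mh_nv_n(z_n)(1+o(1)).
\]
So $z_n$ is a fixed point, contrary to $m\ge2$.
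\end{proof}

\subsection{Proof of Theorem \ref{second}}\label{pf2}
\begin{proof}[Proof of Theorem \ref{second}]
Lemma \ref{limit} shows that (1) implies (2). Assume (2), so that $d\ge3$. Translating the variable, or multiplying a polynomial by a constant, does not change the conjugacy classes of its relaxed Newton maps. As these operations form a connected group, we may work in the space $\PP\cong\C^{d-1}$ of monic centered polynomials. Let $\PP^*\subset\PP$ consist of those with simple roots. Let $\mathcal B$ be the open set of $(F,h)\in\PP^*\times(0,1)$ for which $N_{h,F}$ has an attracting cycle of period $m$.

\smallskip\noindent\textbf{Step 1: decreasing the step.}
The given cycle avoids the zeros of $P'$, so it persists under small perturbations of $(P,1)$. This gives a path $F_h$, $h_1\le h\le1$, with $F_1=P$ and $(F_h,h)\in\mathcal B$ for $h<1$. Let $\rho$ be the multiplier of the cycle at $h_1$.

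We continue the path by a standard deformation, compare \cite{HK1,Kr}. In a linearizing coordinate $\zeta$ at each root, take the complex structure induced by $\zeta|\zeta|^{x-1}$, where $0<x\le1$. Spread it over the basins by the dynamics, and keep the standard structure elsewhere. Straightening, with $\infty$ fixed, gives a continuous family of rational maps $f$ of degree $d$. Each has a cycle of period $m$ with multiplier $\rho$, a repelling fixed point at $\infty$, and $d$ finite fixed points $r_j$ with multiplier $1-h=(1-h_1)^x$. Comparing poles and residues,
\[
\frac1{z-f(z)}=\frac1h\sum_j\frac1{z-r_j}.
\]
So $f$ is a relaxed Newton map with step $h$. After centering, we obtain $F_h\in\PP^*$ for all $0<h\le h_1$.

\smallskip\noindent\textbf{Step 2: the limit of a hypersurface.}
Let $W$ be the set of $(F,h)\in\PP^*\times(\C\setminus\{0,d\})$ for which $N_{h,F}$ has a cycle of exact period $m$ with multiplier $\rho$. It is constructible. Since $\rho\ne1$, it is closed in $\PP^*\times(\C\setminus\{0,d\})$, and it is locally a finite union of level sets of holomorphic functions. By Lemma \ref{limit}, its closure $\overline W$ in $\PP\times\C$ meets $\{h=0\}$ only inside
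\[
\mathcal C=\{F\in\PP:\ F'\text{ has a multiple zero}\}.
\]
Hence $\overline W$ is an algebraic hypersurface $\{\Psi(F,h)=0\}$. It is invariant under the scalings $F(z)\mapsto\lambda^dF(z/\lambda)$. So $\Psi$ is weighted homogeneous in the coefficients of $F$, with positive weights.

Factor $\Psi$, as a polynomial in $F$, over the algebraic closure of $\C(h)$. Its irreducible factors $\Psi_i$ are weighted homogeneous of positive degree. We regard their coefficients as convergent Puiseux series in small $h>0$. Multiplying by a power of $h$, we may assume that $\Psi_i(\cdot,h)$ has a nonzero limit $\Psi_i(\cdot,0)$. Let $Z_{i,h}\subset\PP$ be the zero set of $\Psi_i(\cdot,h)$. For small $h>0$, these sets make up the fiber of $\overline W$ over $h$. They are irreducible by the Bertini--Noether theorem, which says that an absolutely irreducible polynomial remains so under all but finitely many specializations of the parameter.

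Each $Z_{i,0}$ is a nonempty hypersurface, by homogeneity. By Hurwitz's theorem its points are limits of points of $Z_{i,h}$, so $Z_{i,0}\subset\mathcal C$. On the other hand, $\mathcal C$ is an irreducible hypersurface. Indeed, it is parametrized by the value $F(0)$ and a monic polynomial $G$ of degree $d-3$, through $F'=d(z-z_0)^2G(z)$, where $z_0$ is determined by the centering. Therefore
\[
Z_{i,0}=\mathcal C\qquad\text{for every }i.
\]
In particular $Q\in Z_{i,0}$. Restrict $\Psi_i(\cdot,h)$ to a line through $Q$ which is not contained in $\mathcal C$. One of its zeros tends to $Q$ as $h\to0$. So for small $h_2\in(0,h_1)$ and every $i$, there is a continuous path $G_{i,h}\in Z_{i,h}\cap\PP^*$, $0\le h\le h_2$, with $G_{i,0}=Q$.

\smallskip\noindent\textbf{Step 3: joining the paths.}
Choose $i$ with $F_{h_2}\in Z_{i,h_2}$. The set $Z_{i,h_2}\cap\PP^*$ is Zariski open in an irreducible variety, so it contains a path from $F_{h_2}$ to $G_{i,h_2}$. Follow $(F_h,h)$ from $h=1$ down to $h_2$, then this path at height $h_2$, and then $(G_{i,h},h)$ down to $h=0$. Apart from its endpoints, the resulting path lies in $\mathcal B$. As $\mathcal B$ is open, a small change of the $h$-coordinate near the middle part makes $h$ strictly decreasing along the path. It is then the graph of the required family $P_h$.
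\end{proof}

\end{document}
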